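# Almost linear filamentation in the two-dimensional Euler equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero solution of the Euler equation on $\mathbb T^2$ with Hölder continuous vorticity stretches material lines, on average, by a factor $T^{1-o(1)}$ by time $T$. The exponent $1$ is optimal. Consequently, for a dense $G_\delta$ set of data in $W^{1,p}$, $p>2$, or in $C^1$, even the $L^1$ norm of $\nabla\omega$ exceeds $t^{1-o(1)}$ along a sequence of times. For generic data in $H^s$, $s>1$, the $H^s$ norm exceeds $t^{s-o(1)}$ in the same sense. This strengthens the theorem of Alazard and Said on generic unboundedness.

## 1. Introduction

On $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ consider
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi),\qquad \Delta\psi=\omega .$$
All vorticities have mean zero, and a subscript $0$ on a function space records this. Let $\Phi_t$ be the flow of $u$. Its mean stretching is
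$$L(t)=\int_{\mathbb T^2}|D\Phi_t(x)|\,dx\ \ge 1,$$
where $|\cdot|$ is the operator norm.

### Known results

Yudovich conjectured that vorticity gradients grow without bound for a substantial set of data. The best result we know that covers the whole phase space is due to Alazard and Said [AS]. They prove:

* $\sup_{t\ge0}\|D\Phi_t\|_{L^\infty}=\infty$ for every nonzero $\omega_0\in H_0^s$, $s>1$;
* $\sup_{t\ge0}\|\nabla\omega(t)\|_{L^p}=\infty$ for a dense $G_\delta$ set of data in $W_0^{1,p}$, $p>2$, with analogues in $C_0^1$ and $H^s_0$.

They state no rate. Following the constants in their proof gives $\max_{t\le T}\|D\Phi_t\|_{L^\infty}\gtrsim (T/\log T)^{1/4}$.

Linear or faster rates were known for special classes of data. Nadirashvili [N] and Drivas, Elgindi and Jeong [DEJ] treat neighbourhoods of suitable stable steady states. Denisov [D] found superlinear growth of $\|\nabla\omega\|_{L^\infty}$ on the torus, and Jeong, Yao and Zhou [JYZ] obtained it on an open set of data. Much faster growth occurs in particular constructions [KS, Z, CZ]. None of these results applies to a dense set of data.

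### New results

**Theorem 1.** *Let $0<\alpha<1$ and let $\omega_0\in C_0^\alpha(\mathbb T^2)$ be nonzero. There is $C=C(\omega_0,\alpha)$ such that for all $T\ge2$,*
$$L(T)\ge T\exp\big(-C\sqrt{\log\Lambda}\big),\qquad\text{where }\Lambda=T+\max_{0\le t\le T}L(t).\tag{1}$$
*In particular,*
$$\max_{0\le t\le T}\|D\Phi_t\|_{L^1}\ge T\exp\big(-2C\sqrt{\log T}\big).\tag{2}$$

To deduce (2) from (1), note that either the maximum exceeds $T$ or $\Lambda\le T^2$. Shear flows have $L(t)\le 1+Ct$, so the power of $T$ is optimal.

**Theorem 2.** *Let $(\mathcal X,\mathcal N,s)$ be one of the following:*

* *$s\ge1$ is an integer, $\mathcal X=W_0^{s,p}(\mathbb T^2)$ with $2<p<\infty$ or $\mathcal X=C_0^s(\mathbb T^2)$, and $\mathcal N(\omega)=\|D^s\omega\|_{L^1}$;*
* *$s>1$ is real, $\mathcal X=H_0^s(\mathbb T^2)$, and $\mathcal N(\omega)=\|\omega\|_{H^s}$.*

*Then the set of $\omega_0\in\mathcal X$ such that*
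$$\limsup_{t\to\infty}\frac{\mathcal N(\omega(t))}{t^s\exp(-(\log t)^b)}=\infty\qquad\text{for every }b>\tfrac12$$
*is a dense $G_\delta$ subset of $\mathcal X$.*

Thus generic data in $W_0^{1,p}$ satisfy
$$\limsup_{t\to\infty} t^{-1+\varepsilon}\|\nabla\omega(t)\|_{L^1}=\infty\qquad\text{for all }\varepsilon>0.$$
This improves the main theorem of [AS] in two ways. It gives an almost linear rate, and it replaces $L^p$ by $L^1$. By the coarea formula, the $L^1$ norm is the integrated length of the vorticity contours. We do not remove the subpolynomial loss, and we make no claim about genericity in the $C^\infty$ topology.

### Method

If $L(T)$ is much smaller than $T$, the pressure gradient is small most of the time (§2). This forces the velocity to be close to a shear flow (§3). However, the profile and direction of the shear may change, so later shearing could undo earlier shearing.

To exclude this, we puncture the torus at random fluid particles and follow the twisting about individual curves (§§4–6). Crossing a strongly twisted curve produces a much more complicated curve. While two such curves are not crossed, they enclose the same particles, and hence the same vorticity. They therefore keep twisting in the same direction.

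Section 2 adapts the rotation identity and the use of chords in [AS]. Averaging topological quantities over configurations of particles goes back to work such as [GL, GG]. Our twisting numbers are a form of the annular projections of Masur and Minsky [MM]. Section 5 uses an energy increment, as in Szemerédi's regularity lemma. Section 7 follows the perturbation idea of Koch [K] and the Baire argument of [Ha, AS].

### Conventions

In §§2–6, $\omega_0$, $T$ and $\Lambda$ are as in Theorem 1. Positive constants $c,C$ depend only on $\omega_0$ and $\alpha$. We lift $\Phi_t$ to $\mathbb R^2$ when convenient and write $a\wedge b=a_1b_2-a_2b_1$.

We use the classical theory [MB]. The solution is global, $\Phi_t$ is an area-preserving $C^1$ diffeomorphism, and $\omega(t)\circ\Phi_t=\omega_0$. Uniformly in time,
$$\|u(t)\|_{L^2}=E>0,\qquad \|u(t)\|_{C^{1/2}}+\|Du(t)\|_{L^{18}}\le C.\tag{3}$$
The pressure $P$ satisfies
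$$\partial_t^2\Phi_t=-\nabla P\circ\Phi_t,\qquad \Delta P=2\det Du.\tag{4}$$
Since $\det D\Phi_t=1$, we also have $\|D(\Phi_t^{-1})\|_{L^1}=L(t)$.

## 2. Stretching controls the pressure

**Proposition 3.** $\displaystyle\int_0^T\|\nabla P(t)\|_{L^\infty}^4\,dt\le C L(T)\log\Lambda .$

*Proof.* For $\xi\in\mathbb R^2\setminus\{0\}$ put
$$w=\Phi_t(x+\xi)-\Phi_t(x),\qquad v=\frac w{|w|},\qquad \vartheta(x,\xi)=\int_0^T\frac{w\wedge\partial_tw}{|w|^2}\,dt.$$
Thus $\vartheta$ is the total angle through which the chord turns. Let $B=Du(t,\Phi_t(x))$, $\delta=\Lambda^{-1-2/\alpha}$ and $\rho=\delta^2\Lambda^{-2}$.

*Step 1: short chords evolve like tangent vectors.* We claim that for $|\xi|=\rho$ and $t\le T$,
$$\int_{\mathbb T^2}\Big|\frac{\partial_tw}{|w|}-Bv\Big|\,dx\le \frac C\Lambda.\tag{5}$$
With $y=\Phi_t(x)$ and $y'=\Phi_t(x+\xi)$, the integrand equals
$$\frac{|u(y')-u(y)-Du(y)(y'-y)|}{|y'-y|}.$$
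Write $u=u^\delta+u'$, where $u^\delta$ is a mollification at scale $\delta$. The contribution of $u^\delta$ is at most $C\delta^{-2}|w|$. Its integral is at most $C\delta^{-2}\rho L(t)\le C/\Lambda$.

For $u'$ we use the standard inequality (see [H])
$$|u'(y')-u'(y)|\le C|y'-y|\big(\mathcal M|Du'|(y)+\mathcal M|Du'|(y')\big),$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator. By area preservation and the $L^2$ maximal theorem, $u'$ contributes to (5) at most
$$C\|Du'\|_{L^2}\le C\sup_{|z|\le\delta}\|\omega(t,\cdot+z)-\omega(t)\|_{L^2}.$$
For $|z|\le\delta$, Hölder continuity of $\omega_0$ and Jensen's inequality give
$$\|\omega(t,\cdot+z)-\omega(t)\|_{L^2}^2\le C\int|\Phi_t^{-1}(y+z)-\Phi_t^{-1}(y)|^\alpha dy\le C(\delta\Lambda)^\alpha=C\Lambda^{-2}.$$
This proves (5).

*Step 2: rotation controls the pressure.* For a trace-free matrix $B$ and a unit vector $v$,
$$(B_{21}-B_{12})\,(v\wedge Bv)=|Bv|^2+\det B.$$
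By rotation invariance it suffices to check this for $v=e_1$, where it is immediate. In our case $B_{21}-B_{12}=\omega_0(x)$, and $\int\det B\,dx=0$ by (4). Hence (5) gives
$$\int_0^T\!\!\int|Bv|^2dx\,dt\le\int\omega_0(x)\,\vartheta(x,\xi)\,dx+C\qquad(|\xi|=\rho).\tag{6}$$
Moreover $|\det B|\le|Bv||B|\le|Bv|^{1/2}|B|^{3/2}$. By (3), (4) and Hölder's inequality,
$$\|\nabla P\|_{L^\infty}\le C\|\det B\|_{L^3}\le C\|Bv\|_{L^2}^{1/2}\|B\|_{L^{18}}^{3/2}\le C\|Bv\|_{L^2}^{1/2}.\tag{7}$$

*Step 3: stretching controls rotation.* Choose $R=C\Lambda$ so large that $|w-\xi|\le R/2$ for all $t\le T$. Then $|\vartheta|\le\pi/2$ when $|\xi|=R$. The radial derivative of $\vartheta$ in $\xi$ has modulus at most
$$\frac{|D\Phi_T(x+\xi)|}{|\Phi_T(x+\xi)-\Phi_T(x)|}.$$
Integrating along rays and translating $x$, we obtain
$$\int_{S^1}\!\int_{\mathbb T^2}|\vartheta(x,\rho e)|\,dx\,de\le C+\int_{\mathbb T^2}|D\Phi_T(x)|\int_{\rho<|\xi|<R}\frac{d\xi}{|\xi|\,|\Phi_T(x)-\Phi_T(x-\xi)|}\,dx.$$
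The map $\xi\mapsto\Phi_T(x)-\Phi_T(x-\xi)$ is an area-preserving bijection of $\mathbb R^2$. Among sets of given area, a centred disc maximizes the integral of $1/|y|$. So each annulus $r\le|\xi|<2r$ contributes at most $4\pi$ to the inner integral, and $C\log\Lambda$ such annuli suffice.

Hence $\int|\vartheta(x,\xi)|\,dx\le CL(T)\log\Lambda$ for some $\xi$ with $|\xi|=\rho$. Combine this with (6) and (7). ∎

## 3. Small pressure forces shear

**Lemma 4.** *There is a finite set $\mathcal Q$ of pairwise nonparallel primitive vectors of $\mathbb Z^2$, depending only on $\omega_0$, with the following property. If $\tau$ is large and*
$$\int_{t_*}^{t_*+\tau^2}\|\nabla P\|_{L^\infty}dt\le\tau^{-4},\tag{8}$$
*then $\|q\cdot u(t_*)\|_{L^\infty}\le C\tau^{-2}$ for some $q\in\mathcal Q$.*

*Proof.* By (4), the velocity of each particle changes by at most $\tau^{-4}$ on this interval. Therefore
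$$|\Phi_{t_*+t}(x)-\Phi_{t_*}(x)-t\,u(t_*,\Phi_{t_*}(x))|\le\tau^{-2}\qquad(0\le t\le\tau^2).\tag{9}$$

Let $\eta=E/10$, and suppose that $w=u(t_*,y)-u(t_*,y')$ has $|w|\ge\eta$. The velocities of the two corresponding particles differ by at least $\eta/2$ throughout the interval. By the Hölder bound in (3), the particles stay a fixed distance apart on the torus. So (9) gives
$$\operatorname{dist}(y-y'+tw,\mathbb Z^2)\ge c\qquad(0\le t\le\tau^2).$$
Fix a Fejér kernel $F$, of mean $1$, with $F\le1/2$ at distance at least $c$ from $\mathbb Z^2$. Averaging $F(y-y'+tw)$ over $t$ gives
$$\frac12\le\sum_{q\ne0}|\widehat F(q)|\min\Big(1,\frac1{\pi\tau^2|q\cdot w|}\Big).$$
Let $\mathcal Q$ contain one primitive vector parallel to each nonzero frequency of $F$. Then $|q\cdot w|\le C\tau^{-2}$ for some $q=q(w)\in\mathcal Q$.

For large $\tau$, no vector of length at least $\eta$ has scalar product of modulus at most $2C\tau^{-2}$ with two different elements of $\mathcal Q$. Thus $q(w)$ is unique and locally constant in $w$.

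The set $Z=u(t_*,\mathbb T^2)$ is path connected. Its diameter is at least $E$, because $u$ has mean zero. Choose $b\in Z$ and a path $z(\cdot)$ in $Z$ along which $|z-b|$ goes from $10\eta$ to $\eta$ and stays at least $\eta$. Along this path $q(z-b)$ has a constant value $q$.

Let $a\in Z$. One of the intervals $[\eta,2\eta]$ and $[9\eta,10\eta]$ is at distance at least $\eta$ from $|a-b|$. Take a subpath on which $|z-b|$ stays in that interval and traverses it. On this subpath $|z-a|\ge\eta$, so $q(z-a)$ has a constant value $q'$.

The difference of the endpoints of the subpath has length at least $\eta$. Its scalar products with $q$ and $q'$ have modulus at most $2C\tau^{-2}$. Hence $q'=q$, and so $|q\cdot(a-b)|\le2C\tau^{-2}$. Since $a$ is arbitrary and $u$ has mean zero, the lemma follows. ∎

### Setting up the proof of Theorem 1

Put
$$K=\exp\sqrt{\log\Lambda},\qquad\text{so that}\qquad\log\Lambda=(\log K)^2\le K.$$
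We will find $A=A(\omega_0,\alpha)\ge2$ such that, for sufficiently large $K$, the inequality
$$L(T)\le TK^{-30A}\tag{10}$$
is impossible. This proves (1). Indeed, when $K$ is bounded so is $T$, and then (1) follows from $L\ge1$ by enlarging $C$.

From now until the end of §6, assume (10) and that $K$ is large. The constants $c,C$ do not depend on $A$.

Let $M=\lceil TK^{-A}\rceil$, $\tau=T/M$ and $t_m=m\tau$. Since $L(T)\ge1$,
$$\tfrac12K^A\le\tau\le K^A,\qquad L(T)\le M\tau^{-29},\qquad M\ge\tau^{29}.$$
For $0\le m<M$, *window $m$* is the interval $[t_m,t_{m+1}]$. Call it *calm* if $t_m+\tau^2\le T$ and (8) holds with $t_*=t_m$.

If (8) fails, Hölder's inequality gives $\int_{t_m}^{t_m+\tau^2}\|\nabla P\|_{L^\infty}^4\ge\tau^{-22}$. These intervals overlap at most $\tau+1$ times. By Proposition 3, the number of windows that are not calm is at most
$$\tau+C\tau^{23}L(T)\log\Lambda\le M/\tau.\tag{11}$$

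Lemma 4 assigns a vector of $\mathcal Q$ to each calm window. Some $q_*$ is assigned to a set $\mathcal V$ of at least $cM$ windows. Call the other calm windows *oblique*.

Change coordinates by a matrix of $SL_2(\mathbb Z)$ with first row $q_*$, taken from a fixed finite list. Denote the new coordinates by $(z_1,z_2)$ and keep the letters $u,\psi,\Phi$. We still have $u=\nabla^\perp\psi$, and norms change by bounded factors.

Let $f=|q_*|^{-2}\omega$. It is bounded and constant along trajectories. In the new coordinates the coefficient of $\partial_1^2$ in the original Laplacian is $|q_*|^2$. Therefore
$$U_m(\zeta):=\int_{\mathbb T}u_2(t_m,\zeta,z_2)\,dz_2\qquad\text{satisfies}\qquad U_m'(\zeta)=\int_{\mathbb T}f(t_m,\zeta,z_2)\,dz_2.\tag{12}$$

For $m\in\mathcal V$ we have $|u_1(t_m)|\le C\tau^{-2}$, so $\psi(t_m)$ is within $C\tau^{-2}$ of its vertical average. Interpolating with the $C^{1,1/2}$ bound on $\psi$ gives $|u_2(t_m,z)-U_m(z_1)|\le C\tau^{-2/3}$. Together with (3) and (9), this yields the following.

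**(V)** In a window $m\in\mathcal V$, the first coordinate of each particle varies by at most $C/\tau$. A particle starting the window at $z$ has total vertical displacement $\tau U_m(z_1)+O(\tau^{1/3})$. Also $\int U_m=0$ and $\|U_m\|_{L^1}\ge c_1$, with $c_1=c_1(\omega_0)>0$.

**(O)** In an oblique window there is a primitive vector $q$, not parallel to $e_1$ and with $|q|\le C$, such that $q\cdot z$ varies by at most $C/\tau$ along each trajectory.

## 4. Twisting about curves

Fix a set $X\subset\mathbb T^2$ of $n\ge3$ *marked particles*, and let $S=\mathbb T^2\setminus X$. A *curve* is an isotopy class in $S$ of simple closed curves that are noncontractible in $\mathbb T^2$. We write $i(\cdot,\cdot)$ for the geometric intersection number in $S$.

A curve is *vertical* if it is homologous in $\mathbb T^2$ to a vertical circle. We orient such curves upwards. Fix a horizontal circle $\Gamma\subset S$, and for vertical $\gamma$ put
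$$N(\gamma)=i(\gamma,\Gamma)\ge1.$$

Assume that at each time $t_m$ the marked particles have distinct first coordinates. These coordinates cut $\mathbb T$ into $n$ open arcs, called *gaps*. To a gap $G$ at time $t_m$ we attach the vertical curve and the number
$$\gamma_G=\Phi_{t_m}^{-1}(\{\zeta\}\times\mathbb T)\quad(\zeta\in G),\qquad g(G)=\frac1{|G|}\int_GU_m'.$$
By (12), $g(G)$ is the mean of $f(t_m)$ over $G\times\mathbb T$.

**Lemma 5.** *Vertical curves can be given colours in $\mathbb Z/n\mathbb Z$ so that:*

1. *at each time $t_m$, the colour of $\gamma_G$ increases by one from each gap to the next on its right;*
2. *distinct curves of the same colour have positive intersection number.*

*Moreover, for distinct gaps $G,G'$ at the same time, the set of marked particles met when going right from $G$ to $G'$ depends only on the pair $(\gamma_G,\gamma_{G'})$.*

*Proof.* Fix a vertical circle $\gamma_*\subset S$. Choose an integral 2-chain in $\mathbb T^2$ with boundary $\gamma-\gamma_*$. Its multiplicities at the points of $X$ define an element
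$$\mu(\gamma)\in\mathbb Z^X/\mathbb Z(1,\dots,1).$$
This is independent of the chain and invariant under isotopy in $S$. Define the colour of $\gamma$ as the sum of its coordinates modulo $n$.

The difference $\mu(\gamma_{G'})-\mu(\gamma_G)$ is the indicator of the particles between $G$ and $G'$. This gives (1). It also gives the last assertion, since a nonempty proper subset is determined by its indicator modulo constants.

Two disjoint vertical curves cut $\mathbb T^2$ into two annuli. If their colours agree, one annulus contains no point of $X$, so the curves are isotopic in $S$. This gives (2). ∎

Give $S$ a complete hyperbolic metric of finite area. We use the following standard facts [FM, Chapter 1; B, Chapter 4].

* Each curve has a unique simple geodesic representative, and distinct representatives realize the intersection number.
* A simple closed geodesic of length $l$ has an embedded collar of half-width $r_0$, where $\sinh r_0\,\sinh(l/2)=1$.

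Let $\gamma$ be vertical, with geodesic length $l$. The annular cover $\widehat S$ associated with $\gamma$ is $\mathbb R_r\times(\mathbb R/l\mathbb Z)_\phi$, with metric $dr^2+\cosh^2r\,d\phi^2$. Here $\phi$ increases along $\gamma$, and $r>0$ on its right. Compactify $\widehat S$ by adding the circles $r=\pm\infty$. The *winding* of a path from $r=-\infty$ to $r=+\infty$ is the total increment of $\phi/l$.

If $i(\beta,\gamma)>0$, the geodesic $\beta$ has $i(\beta,\gamma)$ lifts joining the two boundary circles. They are disjoint graphs of the form
$$\phi=\phi_0+\operatorname{arsinh}(b\tanh r),\qquad b\in\mathbb R,\tag{13}$$
so their windings differ by at most $1$. Let $\operatorname{tw}_\gamma(\beta)$ be the winding of one of them, chosen once and for all.

**Lemma 6.** *If $\beta$ and $\beta'$ both have positive intersection number with $\gamma$, then*
$$|\operatorname{tw}_\gamma(\beta)-\operatorname{tw}_\gamma(\beta')|\le\frac{i(\beta,\beta')}{i(\beta,\gamma)}+4.$$

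*Proof.* We may assume $\beta\ne\beta'$. Since $|x\operatorname{arsinh}'(x)|\le1$, the function (13) varies on each side of the collar by at most
$$\log\coth r_0=\log\cosh(l/2)\le l/2.$$
Restricting a lift to the collar therefore changes its winding by at most $1$.

So $\beta$ crosses the collar in $i(\beta,\gamma)$ disjoint arcs, each with winding within $2$ of $\operatorname{tw}_\gamma(\beta)$. The curve $\beta'$ has an arc with winding within $1$ of $\operatorname{tw}_\gamma(\beta')$. By the intermediate value theorem, this arc meets each arc of $\beta$ at least $|\operatorname{tw}_\gamma(\beta)-\operatorname{tw}_\gamma(\beta')|-4$ times. The collar is embedded, so all these points are distinct in $S$. ∎

For each $t$, choose a horizontal circle avoiding $\Phi_t(X)$, and let $\beta_t$ be its preimage under $\Phi_t$. Define the *twist about $\gamma$* and its increments by
$$W_\gamma(t)=\operatorname{tw}_\gamma(\Gamma)-\operatorname{tw}_\gamma(\beta_t),\qquad [W_\gamma]_m=W_\gamma(t_{m+1})-W_\gamma(t_m).$$
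By Lemma 6, changing either horizontal circle changes $W_\gamma(t)$ by at most $4$.

Call a window *rough* if it is not calm, or if it belongs to $\mathcal V$ and two marked particles have the same first coordinate at some time in it.

**Lemma 7.** *Let $n\le\sqrt\tau$ and let $\gamma$ be vertical. The following hold with constants independent of $X$, $n$ and $\gamma$.*

**(a)** *$|W_\gamma(0)|\le4$, $|W_\gamma(T)|\le CL(T)$, and $|[W_\gamma]_m|\le Cn\tau$ for every $m$.*

**(b)** *If $m$ is oblique, then $|[W_\gamma]_m|\le C$.*

*Now let $m\in\mathcal V$ not be rough, and let $G$ be the gap at time $t_m$ with the colour of $\gamma$.*

**(c)** *If $\gamma_G\ne\gamma$, then $|[W_\gamma]_m|\le C$, and $|W_\gamma|\le N(\gamma_G)/N(\gamma)+C$ throughout the window.*

**(d)** *If $\gamma_G=\gamma$, then $[W_\gamma]_m=\tau|G|\,g(G)+O(\tau^{1/3})$.*

*Proof.* (a) The first bound follows from Lemma 6.

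By Fubini's theorem, some horizontal circle $\Gamma'\subset S$ has an image $\Phi_T(\Gamma')$ of length at most $CL(T)$. By the one-dimensional area formula, some horizontal circle avoiding $\Phi_T(X)$ meets this image in at most $CL(T)$ points. Lemma 6 gives the second bound.

At any time some horizontal circle is at distance at least $1/(2n)$ from all marked particles. It avoids them for a further time $c/n$, during which the isotopy class of its preimage is constant. So $W_\gamma$ changes by at most $8$ in time $c/n$. This gives the third bound.

(b) By (O) and $n\le\sqrt\tau$, some closed line $\{q\cdot z=\text{const mod }1\}$ avoids the marked particles throughout the window. Its preimages under $\Phi_t$ define a single curve $\beta$. We have $i(\beta,\gamma)>0$ for homological reasons, and $i(\beta,\beta_t)\le C$. Hence $\operatorname{tw}_\gamma(\beta_t)=\operatorname{tw}_\gamma(\beta)+O(1)$ throughout the window.

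(c) Lemma 5 gives $i(\gamma_G,\gamma)>0$. The gap persists through the window, so $i(\gamma_G,\beta_t)=1$ there. By Lemma 6,
$$W_\gamma(t)=\operatorname{tw}_\gamma(\Gamma)-\operatorname{tw}_\gamma(\gamma_G)+O(1).$$
This gives the first claim. The second follows from Lemma 6 with $\beta=\Gamma$ and $\beta'=\gamma_G$.

(d) Let $Y(t)$ and $Y'(t)$ be the particles bounding the gap, lifted continuously to $\mathbb R^2$ with $0<Y_1'-Y_1<1$. Let $\mathcal A_t\subset S$ be the preimage under $\Phi_t$ of the open vertical strip between them. Let $a_t\subset\mathcal A_t$ be the preimage of the open segment from $Y(t)$ to $Y'(t)$.

The annulus $\mathcal A_t$ has core $\gamma$, so it lifts homeomorphically to an annulus $\widehat{\mathcal A}_t\subset\widehat S$. Both $a_t$ and $\beta_t$ cross the core exactly once. Their lifts $\hat a_t$ and $\hat\beta_t$ through the lifted core therefore join the two boundary circles of $\widehat S$.

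The winding of $\hat\beta_t$ is $\operatorname{tw}_\gamma(\beta_t)$, because straightening a closed curve does not move the ideal endpoints of its lifts. The arcs $a_t$ form a proper homotopy of arcs between two fixed punctures. So the winding $w_*$ of $\hat a_t$ is independent of $t$. The endpoints of $\hat a_t$ are parabolic fixed points, and thus differ from those of $\hat\beta_t$.

We compute the signed intersection number of $\hat\beta_t$ with $\hat a_t$ in two ways. In the closed annulus it equals the difference of windings $w_*-\operatorname{tw}_\gamma(\beta_t)$, up to an error of at most $1$. Since $\hat a_t\subset\widehat{\mathcal A}_t$, it also equals the signed intersection number of the horizontal circle with the segment. That number is $Y_2'(t)-Y_2(t)$, up to an error of at most $1$.

Thus $W_\gamma(t)=Y_2'(t)-Y_2(t)+\text{const}+O(1)$ throughout the window. Now apply (V). ∎

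## 5. Choosing the marked particles

Let $x_1,x_2,\dots$ be independent uniform points of $\mathbb T^2$. Take $X=\{x_1,\dots,x_n\}$, and give $\Gamma$ an independent uniform height. The general position assumptions of §4 hold almost surely.

At each time $t_m$ the positions of the particles are again independent and uniform. So the gap $G$ to the right of a given particle has $\mathbb P(|G|>x)=(1-x)^{n-1}$. In particular,
$$\mathbb P(n|G|\le x)\le x,\qquad \mathbb E(n|G|)^2\le2.\tag{14}$$

Let $j\ge1$, $n\ge2j+2$ and $m\in\mathcal V$. A *block* is a string $G_0,\dots,G_{2j}$ of consecutive gaps at time $t_m$. There are $n$ blocks. The *principal gaps* of the block are $G_0,G_j,G_{2j}$, and their curves are its *principal curves*.

Let $f^-$ be the mean of $f$ over the $j$ marked particles between $G_0$ and $G_j$. Let $f^+$ be the mean over the $j$ marked particles between $G_j$ and $G_{2j}$. Given $\kappa,\lambda>0$, call the block *regular* if:

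* **(R1)** the values of $N$ on its principal curves are at most $\Lambda^2$ and within a factor $K$ of each other;
* **(R2)** the five numbers $g(G_0),g(G_j),g(G_{2j}),f^-,f^+$ are within $4\kappa$ of each other.

Call it *active* if it is regular, $|g(G_0)|\ge9\kappa$, and each principal gap has length at least $\lambda/n$.

In the next lemma and its proof, means are taken over the random sample and over $m\in\mathcal V$.

**Lemma 8.** *There are $\kappa,\lambda>0$, depending only on $\omega_0$, with the following property. For each $\theta\in(0,\lambda]$ there are $j$ and $A_0$, independent of $A$ and $T$, such that for large $K$ some $n\in[2j+2,K^{A_0}]$ satisfies:*

* *the mean proportion of irregular blocks is at most $\theta$;*
* *the mean proportion of active blocks is at least $\lambda$.*

*Proof.* For $\zeta$ in a gap $G$ of the first $n$ particles, write $N_n(\zeta)=N(\gamma_G)$ and $g_n(\zeta)=g(G)$. Let $\langle\cdot\rangle$ denote the average over the sample, over $m\in\mathcal V$ and over $\zeta\in\mathbb T$.

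*Step 1: choice of $\kappa$ and $\lambda$.* Let $\zeta_1,\zeta_2$ be the first coordinates of the first two particles at time $t_m$. Then $\int|g_n|\ge|U_m(\zeta_1)-U_m(\zeta_2)|$. By (V) and Jensen's inequality, $\langle|g_n|\rangle\ge c_1$.

Put $\kappa=c_1/18$. Since $|g_n|\le C$, the gaps with $|g|\ge9\kappa$ have mean total length at least $c$. By Cauchy–Schwarz and (14), their mean proportion is at least $c^2/2=:5\lambda$.

By (14), the mean proportion of blocks with a principal gap shorter than $\lambda/n$ is at most $3\lambda$. So the second assertion of the lemma follows from the first.

*Step 2: choice of $n$.* Adding punctures cannot decrease intersection numbers, so $N_n(\zeta)$ is nondecreasing in $n$. It is at most the number of points of $\Phi_{t_m}(\Gamma)$ on $\{\zeta\}\times\mathbb T$. The area formula therefore gives $\langle N_n\rangle\le C\Lambda$.

The functions $g_n$ are averages of $U_m'$ over finer and finer partitions. Hence, for $n'\le n$, the quantity
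$$\mathcal E(n)=\langle\log_KN_n+g_n^2\rangle$$
satisfies
$$\mathcal E(n)-\mathcal E(n')=\big\langle\log_K(N_n/N_{n'})+(g_n-g_{n'})^2\big\rangle,$$
and both terms on the right are nonnegative. By Jensen's inequality and $\log_K\Lambda=\log K$, we have $0\le\mathcal E(n)\le C\log K$.

Fix an integer $\nu\ge2j+2$ and $\varepsilon>0$. By the pigeonhole principle there is $1\le i\le1+C\varepsilon^{-1}\log K$ such that $n'=\nu^i$ and $n=\nu n'$ satisfy
$$\mathcal E(n)-\mathcal E(n')\le\varepsilon.$$
In particular $n\le K^{A_0}$, where $A_0$ depends only on $\nu$, $\varepsilon$ and $C$.

*Step 3: counting irregular blocks.* Call a gap of the $n$ particles *good* if, on that gap,
$$N_n\le KN_{n'},\qquad |g_n-g_{n'}|\le\kappa,\qquad N_n\le\Lambda^2.$$
By Markov's inequality, the other gaps have mean total length at most
$$\varepsilon':=\varepsilon+\varepsilon\kappa^{-2}+C/\Lambda.$$
Separating the gaps shorter than $\sqrt{\varepsilon'}/n$ and using (14), we see that their mean proportion is at most $2\sqrt{\varepsilon'}$.

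Consider three conditions on a block:

1. it lies in a single gap of the first $n'$ particles;
2. all its gaps are good;
3. $f^-$ and $f^+$ are within $\kappa$ of the means of $f(t_m)$ over the strips $(G_0\cup\dots\cup G_j)\times\mathbb T$ and $(G_j\cup\dots\cup G_{2j})\times\mathbb T$, respectively.

Together they imply regularity. Indeed, $N_{n'}$ and $g_{n'}$ are then constant on the block, $N_{n'}\le N_n\le KN_{n'}$, and the five numbers in (R2) are within $2\kappa$ of $g_{n'}$.

Condition 1 fails for a proportion at most $2j/\nu$ of the blocks. Condition 2 fails for a mean proportion at most $2(2j+1)\sqrt{\varepsilon'}$.

For condition 3, consider the strip from a given particle to the $(j+1)$-st particle on its right. Condition on the two bounding particles and on the labels of the $j$ particles inside. The latter are then independent and uniform in the strip. By Chebyshev's inequality, condition 3 fails for a mean proportion at most $C/(j\kappa^2)$.

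Choose $j$ large, then $\nu$ large and $\varepsilon$ small. For large $K$, the three proportions sum to at most $\theta$. ∎

## 6. Proof of Theorem 1

Take $j$ and $n$ from Lemma 8, with $\theta$ to be fixed below, and set $A=4A_0+6$. Put
$$\Delta=\kappa\lambda\tau/n.$$
For large $K$ we have $n\le\sqrt\tau$ and
$$\Delta\ge K^5,\qquad n\tau^{-2/3}+n^4\tau^{-1}\le K^{-1}.\tag{15}$$
By (11) and (V), the expected number of rough windows is at most $Cn^2M/\tau$.

### Step 1: gains and losses

For $m\in\mathcal V$ and $h\in\mathbb Z/n\mathbb Z$, let $H(m,h)$ be the block whose first gap has colour $h$. Its principal curves have colours $h$, $h+j$, $h+2j$. For each integer $0\le d\le2\log K$ we define two sequences.

The *gain* $a_{h,d}(m)$ equals $1$ if $m\in\mathcal V$, the block $H(m,h)$ is active, and $K^d\le N(\gamma_{G_0})<K^{d+1}$. Otherwise it equals $0$.

The *loss* is
$$e_{h,d}(m)=C_1\Big(n\tau^{-2/3}+n^2\mathbf 1_{\{m\text{ rough}\}}+\sum_Gn|G|\Big)+\frac MK\mathbf 1_{\{m=M-1\}}.$$
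The sum is empty unless $m\in\mathcal V$ and $H(m,h)$ is irregular. In that case it runs over the principal gaps with $K^{d-1}\le N(\gamma_G)<K^{d+2}$. The constant $C_1\ge1$ is large in terms of $\kappa$, $\lambda$, $\|f\|_{L^\infty}$ and the constants of Lemma 7. It does not depend on $\theta$.

By (R1), each active block is counted for exactly one $d$. Lemma 8 gives
$$\mathbb E\,\frac1n\sum_{h,d,m}a_{h,d}(m)\ge\lambda|\mathcal V|\ge cM.$$
Each principal gap of an irregular block is counted for at most three values of $d$. By Cauchy–Schwarz, (14) and (15),
$$\mathbb E\,\frac1n\sum_{h,d,m}e_{h,d}(m)\le CM\Big(\sqrt\theta+\frac{\log K}K\Big).$$
The constants in these two bounds do not depend on $\theta$. We now fix $\theta$ sufficiently small; this fixes $j$, $A_0$ and $A$. For large $K$ there are then a sample, a colour $h$ and an integer $d$ such that, dropping the indices,
$$\sum_ma(m)>8\sum_me(m).\tag{16}$$

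### Step 2: a good starting window

There is $k$ with $a(k)=1$ such that
$$\sum_{m\in I}e(m)\le\frac14\sum_{m\in I}a(m)\quad\text{for every interval }I\subset\{0,\dots,M-1\}\text{ containing }k.\tag{17}$$
Otherwise the support of $a$ is covered by intervals violating (17). A minimal subcover covers each point at most twice, and summing over it contradicts (16).

Let $\sigma$ be the sign of $g(G_0)$ in the block $H(k,h)$. The three principal curves of this block satisfy
$$K^{d-1}\le N<K^{d+2}.\tag{18}$$
Each of the five numbers in (R2), multiplied by $\sigma$, is at least $5\kappa$.

By (17) with $I=\{k\}$, window $k$ is not rough. Lemma 7(d) then gives $\sigma[W_\gamma]_k\ge\Delta$ for each principal curve $\gamma$. So each of the three satisfies
$$\sigma W_\gamma(t_{k+1})\ge\Delta/2\qquad\text{or}\qquad\sigma W_\gamma(t_k)\le-\Delta/2.\tag{19}$$
Fix two of them, $\gamma$ and $\gamma'$, that satisfy the same alternative.

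### Step 3: two twisted curves keep twisting

**Claim.** *If $|W_\gamma|\ge\Delta/4$ and $|W_{\gamma'}|\ge\Delta/4$ at an endpoint of window $m$, then*
$$\sigma[W_\gamma]_m\ge\Delta\,(a(m)-e(m)),\qquad \sigma[W_{\gamma'}]_m\ge\Delta\,(a(m)-e(m)).\tag{20}$$

For rough and oblique windows this follows from Lemma 7(a),(b) and the choice of $C_1$. So let $m\in\mathcal V$ not be rough.

Say that $\gamma$ is *present* if it is the curve of a gap at time $t_m$, and likewise for $\gamma'$. Because of its colour, a present curve is a principal curve of $H(m,h)$, in the same position as in $H(k,h)$. A curve that is not present has increment $O(1)$, by Lemma 7(c). There are three cases.

*Case 1: $H(m,h)$ is irregular.* Then $a(m)=0$. By Lemma 7(d), a present curve with gap $G$ has increment of modulus at most $C\tau|G|+C\tau^{1/3}$. By (18), this gap occurs in the sum defining $e(m)$. Thus (20) holds.

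*Case 2: $H(m,h)$ is regular, $a(m)=0$, and neither curve is present.* Both increments are $O(1)$, so (20) holds.

*Case 3: $H(m,h)$ is regular, and either $a(m)=1$ or one of the two curves is present.* By (R1) and (18), all principal curves of $H(m,h)$ have $N<K^{d+3}$. If $\gamma$ were not present, Lemma 7(c) and (15) would give
$$|W_\gamma|\le K^4+C<\Delta/4$$
throughout the window, contrary to the hypothesis. The same applies to $\gamma'$. So both curves are present.

By Lemma 5, the marked particles between the two curves are the same at times $t_m$ and $t_k$. Since $f$ is transported, its mean $\bar f$ over these particles is also the same. At both times, $\bar f$ is $f^-$, $f^+$ or their average.

At time $t_k$ we have $\sigma\bar f\ge5\kappa$. By (R2) at time $t_m$, it follows that $\sigma g(G)\ge\kappa$ for every principal gap $G$ of $H(m,h)$. If $a(m)=1$, these gaps also have length at least $\lambda/n$. In either case $\sigma\tau|G|g(G)\ge\Delta\,a(m)$, and Lemma 7(d) gives (20). The claim is proved.

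### Step 4: the contradiction

Suppose that $\gamma$ and $\gamma'$ satisfy the first alternative in (19). For $k\le l<M$ put $\Sigma_l=\sum_{m=k}^la(m)\ge1$. We show by induction that both curves satisfy
$$\sigma W(t_{l+1})\ge\tfrac14\Delta\,\Sigma_l.\tag{21}$$
This holds for $l=k$. If it holds for all indices from $k$ to $l-1$, the claim applies to the windows $k+1,\dots,l$. Then (17) and (20) give
$$\frac{\sigma W(t_{l+1})}\Delta\ge\frac12+(\Sigma_l-1)-\frac14\Sigma_l\ge\frac14\Sigma_l,$$
which proves (21).

Take $l=M-1$. By (17) and the last term in the definition of $e$, we have $\Sigma_{M-1}\ge4M/K$. Lemma 7(a) now gives
$$CL(T)\ge|W_\gamma(T)|\ge\frac{\Delta M}K=\frac{\kappa\lambda T}{nK}\ge cTK^{-A_0-1}.$$
For large $K$ this contradicts (10).

Suppose instead that $\gamma$ and $\gamma'$ satisfy the second alternative. The same induction, run backwards, gives
$$-\sigma W(t_l)\ge\tfrac14\Delta\sum_{m=l}^ka(m)\qquad(0\le l\le k)$$
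for both curves. At $l=0$ this contradicts $|W_\gamma(0)|\le4$.

So (10) is impossible for large $K$, and Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

We return to the original coordinates. Write $\mathcal S_t$ for the solution map $\omega_0\mapsto\omega(t)$. In every case of Theorem 2, the Gagliardo–Nirenberg inequality (in $L^1$ or in $L^2$) gives
$$\|\nabla v\|_{L^1}^s\le C_s\|v\|_{L^2}^{s-1}\,\mathcal N(v)\tag{22}$$
for smooth mean-zero $v$.

**Lemma 9.** *Let $\omega_0$ be smooth, and let $a>0$ and $T>0$. There is a smooth $\tilde\omega_0\in\mathcal X$ such that*
$$\|\tilde\omega_0-\omega_0\|_{\mathcal X}\le C_{\mathcal X}\,a,\qquad \mathcal N(\mathcal S_T\tilde\omega_0)\ge c_s\,a\,L(T)^s.$$
*Here $L$ is the mean stretching for the datum $\omega_0$, and the constants depend only on $\mathcal X$ and $s$.*

*Proof.* Choose $e\in\{e_1,e_2\}$ with $\int|D\Phi_Te|\ge L(T)/2$. For integers $k\ge1$ put
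$$\eta_k(x)=ak^{-s}\sin(2\pi k\,x\cdot e^\perp),$$
so that $\|\eta_k\|_{\mathcal X}\le C_{\mathcal X}a$. Let $\omega^k,u^k,\Phi^k$ correspond to the datum $\omega_0+\eta_k$. All estimates below are on $[0,T]$, and implied constants are independent of $k$.

The data are bounded in $C^1$, so $u^k$ is bounded in $C^{1,1/2}$. The energy estimate for the difference of two solutions gives $\|u^k-u\|_{L^2}=O(k^{-s-1})$. By interpolation, $u^k\to u$ in $C([0,T];C^1)$. Hence $D\Phi_T^k\to D\Phi_T$ uniformly.

Write $\omega^k-\omega=\eta_k\circ(\Phi_t^k)^{-1}+r_k$. Then
$$(\partial_t+u^k\cdot\nabla)r_k=-(u^k-u)\cdot\nabla\omega,\qquad r_k(0)=0.$$
Thus $\|r_k\|_{L^2}=O(k^{-s-1})$, and for large $k$,
$$\|\omega^k-\omega\|_{L^2}\le ak^{-s}.\tag{23}$$
It follows that $\|u^k-u\|_{H^1}=O(k^{-s})$. The $H^1$ estimate for the transport equation then gives $\|\nabla r_k\|_{L^2}=O(k^{-s})$.

For an area-preserving map $\Phi$ we have $|\nabla(\eta\circ\Phi^{-1})|\circ\Phi=|D\Phi\,\nabla^\perp\eta|$. Therefore
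$$k^{s-1}\|\nabla(\omega^k-\omega)(T)\|_{L^1}=2\pi a\int|\cos(2\pi k\,x\cdot e^\perp)|\,|D\Phi_T^ke|\,dx+o(1)\longrightarrow4a\int|D\Phi_Te|\,dx.$$
So $\|\nabla(\omega^k-\omega)(T)\|_{L^1}\ge ak^{1-s}L(T)$ for large $k$. With (22) and (23), this yields
$$\mathcal N\big(\omega^k(T)-\omega(T)\big)\ge aL(T)^s/C_s.$$
By the triangle inequality, one of $\omega_0$ and $\omega_0+\eta_k$ has the required property. ∎

Fix $b>1/2$ and let $\varrho_b(t)=t^s\exp(-(\log t)^b)$. Every nonzero smooth datum satisfies
$$\limsup_{t\to\infty}L(t)^s/\varrho_b(t)=\infty.\tag{24}$$
Indeed, otherwise $L(t)=O(t)$, and then (1) gives $L(t)^s/\varrho_b(t)\to\infty$, a contradiction.

For integers $J\ge2$ let
$$\mathcal U_{b,J}=\{\omega_0\in\mathcal X:\ \mathcal N(\mathcal S_t\omega_0)>J\varrho_b(t)\text{ for some }t\ge J\}.$$

*This set is open.* Convergence of data in $\mathcal X$ implies, by the energy estimate, convergence of the velocities in $L^2$ at each fixed time. The vorticities then converge as distributions, and $\mathcal N$ is lower semicontinuous for this convergence.

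*This set is dense.* Nonzero smooth data are dense in $\mathcal X$. Given such a datum and any $a>0$, use (24) to choose $T\ge J$ with $c_saL(T)^s>J\varrho_b(T)$. Lemma 9 gives an element of $\mathcal U_{b,J}$ within distance $C_{\mathcal X}a$ of the datum.

The set in Theorem 2 is the intersection of the sets $\mathcal U_{b,J}$ over all $J\ge2$ and all rational $b>1/2$. By Baire's theorem it is a dense $G_\delta$ set. ∎
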